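\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm, a4paper]{geometry}

\def\norm#1{\|#1\|}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dD}{\dot\Delta}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[MHD equations]{Global well-posedness of the incompressible MHD equations near a constant field in $\dot B^d_{1,1}$ and the ideal limit at any magnetic Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the incompressible MHD equations on $\R^d$, $d\geq2$, are globally well-posed for small perturbations of a nonzero constant magnetic field in the scaling-critical Besov space $\dot B^d_{1,1}$. The ideal system is included, although this space lies a full derivative below the Lipschitz class. The smallness condition depends on the viscosity and the resistivity only through their ratio, which can be any positive number. Earlier uniform results required this ratio to be equal or close to one. We also obtain the ideal limit in the topology of the data, with the optimal rate. The proof combines the Bona-Smith method in the $L^p$ form of Guo, Li and Yin, taken at $p=1$, with an interaction estimate of Glimm type. In three dimensions the corresponding global bound fails in every critical space $\dot B^{3/p}_{p,r}$ with $1<p<\infty$.
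\end{abstract}

\maketitle

\section{Introduction}

This article concerns the incompressible magnetohydrodynamic (MHD) equations
\begin{align}\label{eq:MHD}
\begin{cases}
\p_t u+u\cdot\na u-\mu\Delta u+\na P=B\cdot\na B,\\
\p_t B+u\cdot\na B-\nu\Delta B=B\cdot\na u,\\
\dv u=\dv B=0,
\end{cases}
\end{align}
where $u,B:[0,\infty)\times\R^d\to\R^d$ are the velocity and the magnetic field, $P$ is the total pressure, $\mu\geq0$ is the viscosity and $\nu\geq0$ is the resistivity. The ratio $\mu/\nu$ is the magnetic Prandtl number, and $\mu=\nu=0$ gives the ideal system. We study solutions near the equilibrium $(u,B)=(0,e_1)$. In the Els\"asser variables $z^\pm=u\pm(B-e_1)$ the Cauchy problem reads
\begin{align}\label{eq:Z}
\begin{cases}
\p_t z^\pm\mp\p_1z^\pm+\PP(z^\mp\cdot\na z^\pm)=a\Delta z^\pm+b\Delta z^\mp,\\
\dv z^\pm=0,\\
z^\pm(0)=\phi^\pm,
\end{cases}
\end{align}
where $a=\frac{\mu+\nu}2$, $b=\frac{\mu-\nu}2$ and $\PP$ is the Leray projector. We write $z=(z^+,z^-)$ and $\phi=(\phi^+,\phi^-)$.

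The Alfv\'en waves $z^+$ and $z^-$ travel in opposite directions, and the nonlinearity acts only where they meet. One therefore expects global solutions under a smallness condition that does not degenerate as the dissipation vanishes. For $\mu=\nu=0$ this was proved by Bardos, Sulem and Sulem \cite{BSS} in weighted H\"older spaces. For $\mu=\nu>0$ it was proved by He, Xu and Yu \cite{HXY} and by Cai and Lei \cite{CL} in weighted Sobolev spaces, and by Wei and Zhang \cite{WZ2} through a one-dimensional comparison principle. When $\mu\neq\nu$, the term $b\Delta z^\mp$ keeps converting each wave into the other, so that the two no longer separate. In \cite{WZ1}, Wei and Zhang treated this term in weighted H\"older spaces on a slab, assuming that $|\mu-\nu|/(\mu+\nu)$ is small. To our knowledge, the problem has remained open for a general Prandtl number. There are also global results for $\nu=0$ and fixed $\mu>0$, see \cite{LXZ,AZ}, in which the smallness depends on $\mu$.

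A second question is how much regularity is needed. The uniform results above all concern Lipschitz data, as does the local theory of the ideal system in $B^{d/p+1}_{p,1}$ \cite{MY}. Without a magnetic field that threshold is sharp \cite{BL}. On the other hand, \eqref{eq:Z} is invariant under
\begin{align}\label{eq:scal}
z(t,x)\mapsto z(\lambda t,\lambda x),\qquad(\mu,\nu)\mapsto(\mu/\lambda,\nu/\lambda),
\end{align}
and the critical spaces $\dot B^{d/p}_{p,r}$ have one derivative less. Using the background field, H. Zhang \cite{Zh} gained half of this derivative, locally in time and in Lagrangian coordinates: he treats velocities in $H^s$ with $s>\frac{d+1}2$. We know of no result for the ideal system at the critical regularity.

Our aim is to answer both questions. The main result is the following.

\begin{thm}\label{th1}
Let $d\geq2$ and $\kappa\geq1$. There exist $\delta,C>0$, depending only on $d$ and $\kappa$, with the following property. Assume that $\mu,\nu\geq0$ satisfy
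\begin{align}\label{eq:ratio}
\e:=\max(\mu,\nu)\leq\kappa\min(\mu,\nu).
\end{align}
Then for any $\phi\in\mathcal B_\delta=\{\phi\in\dot B^d_{1,1}:\norm{\phi}_{\dot B^d_{1,1}}\leq\delta,\ \dv\phi^\pm=0\}$, the system \eqref{eq:Z} has a solution $z=\Phi^{\mu,\nu}(\phi)\in C([0,\infty);\dot B^d_{1,1})$, which is unique in $C([0,T];\dot B^d_{1,1})$ for every $T>0$. In addition:

1) (Uniform bounds): for $d\leq s\leq d+2$,
\begin{align}\label{T1}
\sup_{t\geq0}\norm{z(t)}_{\dot B^s_{1,1}}+\e\int_0^\infty\norm{z(t)}_{\dot B^{s+2}_{1,1}}dt\leq C\norm{\phi}_{\dot B^s_{1,1}}.
\end{align}
If also $\phi\in H^\infty$ and $\norm\phi_{\dot B^{d+1}_{1,1}}<\infty$, then $z\in C([0,\infty);H^\infty)$.

2) (Uniform continuous dependence): for $\phi,\psi\in\mathcal B_\delta$, $T>0$ and $N\in\Z$,
\begin{align}\label{T2}
\norm{\Phi^{\mu,\nu}(\phi)-\Phi^{\mu,\nu}(\psi)}_{L^\infty_T\dot B^d_{1,1}}\leq C\norm{\phi-\dot S_N\phi}_{\dot B^d_{1,1}}+Ce^{C2^NT}\norm{\phi-\psi}_{\dot B^d_{1,1}}.
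\end{align}
Hence $\Phi^{\mu,\nu}:\mathcal B_\delta\to C([0,T];\dot B^d_{1,1})$ is continuous, uniformly in $(\mu,\nu)$.

3) (Ideal limit): for $T>0$,
\begin{align}\label{T3}
\norm{\Phi^{\mu,\nu}(\phi)-\Phi^{0,0}(\phi)}_{L^\infty_T\dot B^d_{1,1}}\leq C\sum_{j\in\Z}\min(1,\e T4^j)\,2^{jd}\norm{\dD_j\phi}_{L^1}.
\end{align}
In particular, the left side tends to zero whenever $\e T\to0$.
\end{thm}

Here $\dD_j$ and $\dot S_N$ are the Littlewood-Paley operators recalled in Section 2. Note that \eqref{eq:ratio} allows $\mu=\nu=0$. The next theorem shows that the integrability exponent $1$ cannot be raised.

\begin{thm}\label{th2}
Let $d=3$, $\mu=\nu=0$ and $X=\dot B^{3/p}_{p,r}$ with $1<p<\infty$, $1\leq r\leq\infty$. For any $\delta,K>0$ there is a pair $\phi$ of divergence-free $C_c^\infty$ fields with $\norm\phi_X\leq\delta$, whose $H^\infty$ solution either blows up in finite time or satisfies $\norm{z(t)}_X>K\norm\phi_X$ at some time $t>0$.
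\end{thm}

\begin{rem}
The norm of $\dot B^d_{1,1}$ carries no weight and is invariant under \eqref{eq:scal}. The space contains $W^{d+1,1}$. It also contains functions that behave like $|x|^\alpha$ near the origin or like $|x|^{-\alpha}$ at infinity, for any $\alpha>0$. So the vorticity and the current may be unbounded, and the energy may be infinite. For a general constant field $B_0\neq0$, the smallness condition becomes $\norm\phi_{\dot B^d_{1,1}}\leq\delta|B_0|$. Every perturbation in $\dot B^d_{1,1}$ is thus admissible in a strong enough field.
\end{rem}

\begin{rem}
The estimate \eqref{T3} is optimal. If $\mu=\nu$ and $\phi^-=0$, then $z^-=0$ and $z^+=e^{t\p_1+\e t\Delta}\phi^+$, and the two sides of \eqref{T3} are comparable.
\end{rem}

\begin{rem}
Our $\delta$ depends on $\kappa$, and we do not treat the case in which exactly one of $\mu,\nu$ vanishes. Also, $\dot B^d_{1,1}$ does not contain all the data considered in \cite{BSS,HXY,CL,WZ1,WZ2}, since it requires $\na^d\phi$ to be integrable in every direction.
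\end{rem}

The proof follows the scheme by which Guo, Li and Yin \cite{GLY} obtained the inviscid limit of the Navier-Stokes equations in $B^{d/p+1}_{p,1}$. They carried the Bona-Smith method \cite{BS} over to the $L^p$ setting, uniformly in the viscosity. A Lipschitz estimate one derivative below the data and a bound one derivative above it combine into an estimate which here takes the form
\begin{align}\label{eq:BS}
\sup_{t\geq0}\norm{\Phi^{\mu,\nu}(\phi)(t)-\Phi^{\mu,\nu}(\dot S_N\phi)(t)}_{\dot B^d_{1,1}}\leq C\norm{\phi-\dot S_N\phi}_{\dot B^d_{1,1}}.
\end{align}
Their argument rests on a transport-diffusion estimate which needs a velocity in $L^1_t\mathrm{Lip}$ and a scalar diffusion. We have neither. In place of the first we use that, for $p=1$, the product of two counter-propagating frequency blocks is integrable in space and time. This comes from the interaction functional of Glimm \cite{Gl}; Tartar \cite{Ta} used such $L^1$ product estimates for semilinear systems on the line. In place of the second we cut each dyadic annulus into balls so small that the Laplacian is almost a constant on each of them. The damping $a$ then beats the conversion $|b|$ in $L^1$ whenever $|b|<a$.

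\section{Preliminaries}

We first fix the notation and then prove the three estimates on which the argument rests. The standard facts on Besov spaces that we use are in \cite{BCD}. In Sections 2 and 3, constants depend only on $d$ and $\kappa$.

Let $\chi$ be a smooth radial function supported in $\{|\xi|\leq\frac43\}$ and equal to $1$ on $\{|\xi|\leq\frac34\}$. Then $\varphi(\xi)=\chi(\xi/2)-\chi(\xi)$ is supported in $\{\frac34\leq|\xi|\leq\frac83\}$. For $j\in\Z$ set $\dD_j=\varphi(2^{-j}D)$, $\dot S_j=\chi(2^{-j}D)$, $f_j=\dD_jf$ and
\[
\norm f_s=\norm f_{\dot B^s_{1,1}}=\sum_{j\in\Z}2^{js}\norm{f_j}_{L^1}.
\]
The space $\dot B^d_{1,1}$ consists of the continuous functions which vanish at infinity and satisfy $\norm f_d<\infty$. It is a Banach algebra, and $\sum_j\norm{f_j}_{L^\infty}\leq C\norm f_d$. We apply $\norm\cdot_s$ only to elements of this space, and allow the value $+\infty$. Let $E$ be the space of pairs $f=(f^+,f^-)$ of real divergence-free fields in $\dot B^d_{1,1}$. The norm of a pair is the sum of the norms of its components. For $f,g\in E$, the term $\PP(g^\mp\cdot\na f^\pm)=\PP\dv(f^\pm\otimes g^\mp)$ is well defined in $\dot B^{d-1}_{1,1}$. A solution on $[0,T]$ is an element of $C([0,T];E)$ which satisfies \eqref{eq:Z} in the sense of distributions.

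We need a finer decomposition. There is $C_0=C_0(d)\geq1$ such that, if $|\xi_0|\leq\frac83$, $0<\eta\leq1$ and $\widehat h$ is supported in the ball $2^jB(\xi_0,\eta)$, then
\begin{align}\label{eq:lap}
\norm{(\Delta+4^j|\xi_0|^2)h}_{L^1}\leq C_0\eta4^j\norm h_{L^1}.
\end{align}
Indeed, in the variable $\zeta=(2^{-j}\xi-\xi_0)/\eta$ the operator acts on $h$ through the symbol $-4^j(2\eta\,\xi_0\cdot\zeta+\eta^2|\zeta|^2)\chi(\zeta/2)$, whose kernel has $L^1$ norm $O(\eta4^j)$. We fix
\[
\eta=(4C_0\kappa)^{-1}.
\]
Choose finitely many points $\xi_\theta\in\operatorname{supp}\varphi$ and functions $\psi_\theta\in C_c^\infty(B(\xi_\theta,\eta))$ with $\sum_\theta\psi_\theta=1$ on $\operatorname{supp}\varphi$. Put $\dD_{j\theta}=\psi_\theta(2^{-j}D)\dD_j$ and $f_{j\theta}=\dD_{j\theta}f$. These pieces are complex valued, and $f_j=\sum_\theta f_{j\theta}$.

Fix $T>0$. We call $f\in C([0,T];E)$ \emph{regular} if $f_j\in C^1([0,T];L^1)$ for all $j$. Every solution is regular. A \emph{drift} is an element $v\in C([0,T];E)$ with $|\dot S_jv^\pm|\leq\frac12$ for all $j$. This condition holds if $\sup_t\norm{v(t)}_d$ is small enough. A drift defines the transport operators
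\[
D_j^\pm=\p_t+(\mp e_1+\dot S_{j-3}v^\mp)\cdot\na.
\]
For a regular $f$ equipped with a drift $v$, we set
\begin{gather*}
n_j(f;t)=\sum_{\theta,\pm}\norm{f^\pm_{j\theta}(t)}_{L^1},\qquad r_j(f;t)=\sum_{\theta,\pm}\norm{D_j^\pm f^\pm_{j\theta}(t)}_{L^1},\\
m_j(f)=n_j(f;0)+\int_0^Tr_j(f;t)\,dt,\qquad\norm f_{Y^s}=\sum_j2^{js}m_j(f).
\end{gather*}
Then $\norm{f_j}_{L^1}\leq n_j\leq C\norm{f_j}_{L^1}$. The vector fields in $D_j^\pm$ are smooth, bounded and divergence free, so
\begin{align}\label{eq:nm}
n_j(f;t)\leq n_j(f;0)+\int_0^tr_j(f;\tau)\,d\tau,\qquad\sup_{t\leq T}\norm{f(t)}_s\leq\norm f_{Y^s}.
\end{align}
We write $L^1_{T,x}$ for $L^1([0,T]\times\R^d)$. The first lemma turns the dissipation into an integrable source.

\begin{lem}\label{lem:diss}
Assume \eqref{eq:ratio}. Let $f$ be regular and equipped with a drift, and put
\begin{align}\label{eq:G}
G^\pm_{j\theta}=D_j^\pm f^\pm_{j\theta}-a\Delta f^\pm_{j\theta}-b\Delta f^\mp_{j\theta}.
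\end{align}
Then for all $j\in\Z$,
\[
m_j(f)+\e4^j\int_0^Tn_j(f;t)\,dt\leq C\Big(n_j(f;0)+\sum_{\theta,\pm}\norm{G^\pm_{j\theta}}_{L^1_{T,x}}\Big).
\]
\end{lem}

\begin{proof}
Fix $j,\theta$ and let $h^\pm=f^\pm_{j\theta}$, $\Lambda=4^j|\xi_\theta|^2\geq4^j/2$. We have
\[
D_j^\pm h^\pm+a\Lambda h^\pm=-b\Lambda h^\mp+(\Delta+\Lambda)(ah^\pm+bh^\mp)+G^\pm_{j\theta}.
\]
Almost everywhere, $D_j^\pm|h^\pm|+a\Lambda|h^\pm|$ is at most the modulus of the right side. Integrate in $x$, add the two inequalities and use \eqref{eq:lap}. For $y=\norm{h^+}_{L^1}+\norm{h^-}_{L^1}$ this gives
\[
y'+\big((a-|b|)\Lambda-C_0\eta4^j(a+|b|)\big)y\leq\sum_\pm\norm{G^\pm_{j\theta}}_{L^1}.
\]
Now $a+|b|=\e$ and $a-|b|=\min(\mu,\nu)\geq\e/\kappa$. By the choice of $\eta$, the coefficient of $y$ is at least $\e4^j/(4\kappa)$. Integration in time gives the bound for $\e4^j\int_0^Ty\,dt$. The bound for $m_j(f)$ follows, because $\norm{D_j^\pm h^\pm}_{L^1}\leq\norm{G^\pm_{j\theta}}_{L^1}+C\e4^jy$ by Bernstein's inequality.
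\end{proof}

Next comes the interaction estimate. Let $f$ and $g$ be regular, each equipped with its own drift. We define
\[
I_{kl}(f,g)=n_k(f;0)n_l(g;0)+\int_0^T\big(r_k(f;t)n_l(g;t)+n_k(f;t)r_l(g;t)\big)dt.
\]
By \eqref{eq:nm} and the product rule,
\begin{align}\label{eq:Imm}
I_{kl}(f,g)\leq m_k(f)m_l(g).
\end{align}
We write $k\wedge l=\min(k,l)$ and $k\vee l=\max(k,l)$.

\begin{lem}\label{lem:int}
For $k,l\in\Z$, $\alpha,\beta\in\{0,1\}$ and $y,y'\in\R^d$,
\[
\int_0^T\!\!\int_{\R^d}|\na^\alpha f_k^\pm(t,x-y)|\,|\na^\beta g_l^\mp(t,x-y')|\,dx\,dt\leq C2^{\alpha k+\beta l}\,2^{(d-1)(k\wedge l)}I_{kl}(f,g).
\]
The same holds with $f_{k\theta}^\pm$ in place of $f_k^\pm$.
\end{lem}

\begin{proof}
The function $\na f_{k\theta}$ is the convolution of $f_{k\theta}$ with a kernel of $L^1$ norm $O(2^k)$, and the claimed bound is uniform in $y,y'$. So we may take $\alpha=\beta=0$. By symmetry and summation over $\theta,\theta'$, it is enough to consider
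\[
h(t,x)=f^-_{k\theta}(t,x-y),\qquad q(t,x)=g^+_{l\theta'}(t,x-y').
\]
These functions satisfy
\[
\p_t|h|+\dv(V|h|)\leq|F|,\qquad\p_t|q|+\dv(V'|q|)\leq|F'|,
\]
where $F,F'$ are translates of $D_k^-f^-_{k\theta}$ and $D_l^+g^+_{l\theta'}$. The first components of the transport fields obey $V_1\geq\frac12$ and $V_1'\leq-\frac12$ everywhere.

Write $x=(x_1,x')$ and set
\[
\rho_h(t,x_1)=\int_{\R^{d-1}}|h|\,dx',\quad\rho_q(t,x_1)=\int_{\R^{d-1}}|q|\,dx',\quad A(t,x_1)=\int_{-\infty}^{x_1}\rho_h(t,\tau)\,d\tau.
\]
Then $0\leq A\leq\norm h_{L^1}$. Integrating the inequality for $|h|$ over a half-space, we find $\p_tA\leq-\frac12\rho_h+\norm F_{L^1}$. Hence the functional $Q(t)=\int A|q|\,dx$ satisfies
\begin{align*}
Q'&\leq\int(\p_tA+V_1'\rho_h)|q|\,dx+\norm h_{L^1}\norm{F'}_{L^1}\\
&\leq-\int_\R\rho_h\rho_q\,dx_1+\norm F_{L^1}\norm q_{L^1}+\norm h_{L^1}\norm{F'}_{L^1}.
\end{align*}
Since $0\leq Q\leq\norm h_{L^1}\norm q_{L^1}$, we obtain
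\[
\int_0^T\!\!\int_\R\rho_h\rho_q\,dx_1dt\leq I_{kl}(f,g).
\]
Finally, for fixed $(t,x_1)$ apply Bernstein's inequality in $x'$ to the factor of lower frequency. This gives $\int|h||q|\,dx'\leq C2^{(d-1)(k\wedge l)}\rho_h\rho_q$, and the lemma follows.
\end{proof}

We split the nonlinear term into a transport part and a remainder:
\begin{align}\label{eq:split}
\dD_{j\theta}\PP(g^\mp\cdot\na f^\pm)=\mathcal T^\pm_{j\theta}(g,f)+\cR^\pm_{j\theta}(g,f),\qquad\mathcal T^\pm_{j\theta}(g,f)=\dot S_{j-3}g^\mp\cdot\na f^\pm_{j\theta}.
\end{align}
A \emph{weight} is a positive sequence $w$ with $2w_j\leq w_{j+1}\leq2^{d+2}w_j$ for all $j\in\Z$. For a family $G=(G^\pm_{j\theta})$ we write
\[
[G]_w=\sum_{j,\theta,\pm}w_j\norm{G^\pm_{j\theta}}_{L^1_{T,x}},
\]
and $[G]_s$ when $w_j=2^{js}$. Since $d\geq2$, the latter is a weight for $d-1\leq s\leq d+2$.

\begin{lem}\label{lem:nl}
Let $f,g$ be regular, each equipped with any drift. For every weight $w$,
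\begin{align}\label{N1}
[\cR(g,f)]_w\leq C\sum_{k,l}w_{k\vee l}\,2^{d(k\wedge l)}I_{kl}(f,g).
\end{align}
For $s\in\{d-1,d\}$,
\begin{align}\label{N2}
[\mathcal T(g,f)]_s\leq C\norm f_{Y^{s+1}}\min\Big(\norm g_{Y^{d-1}},\int_0^T\norm g_d\,dt\Big).
\end{align}
We also have the crude bound
\begin{align}\label{N3}
[\cR(g,f)]_{d-1}+[\mathcal T(g,f)]_{d-1}\leq C\int_0^T\norm f_d\norm g_d\,dt.
\end{align}
\end{lem}

\begin{proof}
At each time, $\norm{\mathcal T^\pm_{j\theta}}_{L^1}\leq C\norm g_d\,2^j\norm{f_j}_{L^1}$. This gives the second bound in \eqref{N2}. Together with the algebra property, it also gives \eqref{N3}. By Lemma \ref{lem:int} and \eqref{eq:Imm},
\[
\norm{\mathcal T^\pm_{j\theta}}_{L^1_{T,x}}\leq C2^jm_j(f)\sum_{l\leq j-4}2^{(d-1)l}m_l(g),
\]
which gives the first bound in \eqref{N2}.

For \eqref{N1}, we use $\PP f^\pm=f^\pm$ and the supports of the Fourier transforms to write
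\[
\cR^\pm_{j\theta}=\sum_{l\leq j-4}\ \sum_{|k-j|\leq2}[\dD_{j\theta}\PP,\,g_l^\mp\cdot\na]f_k^\pm+\sum_{l\geq j-3}\ \sum_{k\leq l+5}\dD_{j\theta}\PP(g_l^\mp\cdot\na f_k^\pm).
\]
The operator $\dD_{j\theta}\PP$ has a matrix kernel $K_j(y)=2^{jd}K(2^jy)$, with $K$ in the Schwartz class. The commutator in the first sum equals
\[
-\int_0^1\!\!\int_{\R^d}K_j(y)\Big(\big(y\cdot\na g_l^\mp\big)(x-\tau y)\cdot\na f_k^\pm(x-y)\Big)dy\,d\tau.
\]
By Lemma \ref{lem:int}, its norm in $L^1_{T,x}$ is at most $C2^{-j}2^{k+l}2^{(d-1)l}I_{kl}\leq C2^{dl}I_{kl}$. Here $l<k$ and $w_j\leq Cw_k$, so the first sum obeys \eqref{N1}.

A term of the second sum has norm at most $C2^k2^{(d-1)(k\wedge l)}I_{kl}\leq C2^{d(k\wedge l)}I_{kl}$, since $k\leq l+5$. As $\sum_{j\leq l+3}w_j\leq Cw_l\leq Cw_{k\vee l}$, the second sum obeys \eqref{N1} as well.
\end{proof}

\section{Proof of Theorem \ref{th1}}

All pairs $(\mu,\nu)$ in this section satisfy \eqref{eq:ratio}. We first estimate arbitrary small solutions and their differences, and then construct solutions. A small solution is always equipped with itself as drift.

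{\bf Step 1.} We show that there is $\delta_2>0$ such that every solution $z$ on $[0,T]$ with $\norm\phi_d\leq\delta_2$ is a drift and satisfies
\begin{align}\label{eq:ap}
\norm z_{Y^s}+\e\int_0^T\norm z_{s+2}\,dt\leq C\norm\phi_s,\qquad d\leq s\leq d+2.
\end{align}

Suppose first that $\sup_{t\leq T}\norm{z(t)}_d\leq\delta_1$, where $\delta_1$ is small. Then $z$ is a drift. By \eqref{eq:Z} and \eqref{eq:split}, the family \eqref{eq:G} is $G=-\cR(z,z)$. For a weight $w$ put
\[
M_w=\sum_jw_j\Big(m_j(z)+\e4^j\int_0^Tn_j(z;t)\,dt\Big).
\]
Lemma \ref{lem:diss} gives
\begin{align}\label{eq:Mw}
M_w\leq C\sum_jw_j\norm{\phi_j}_{L^1}+C[\cR(z,z)]_w.
\end{align}

We do not yet know that $\norm z_{Y^d}$ is finite, so we begin with the truncated weight $w_j=2^{jd}\min(1,2^{N-j})$. Since $w_j\leq2^N2^{j(d-1)}$, the bounds \eqref{eq:Mw} and \eqref{N3} show that $M_w<\infty$. The sequence $2^{-jd}w_j$ is nonincreasing, whence
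\[
w_{k\vee l}2^{d(k\wedge l)}\leq\min(w_k2^{dl},2^{dk}w_l).
\]
We insert this into \eqref{N1} and use the definition of $I_{kl}$, summing over $k$ and $l$ under the time integral:
\begin{align*}
[\cR(z,z)]_w&\leq C\sum_kw_kn_k(z;0)\sum_l2^{dl}n_l(z;0)+C\int_0^T\sum_kw_kr_k(z;t)\sum_l2^{dl}n_l(z;t)\,dt\\
&\leq C\delta_1M_w.
\end{align*}
For $\delta_1$ small, \eqref{eq:Mw} gives $M_w\leq C_1\norm\phi_d$, with $C_1\geq1$ independent of $N$ and $T$. Letting $N\to\infty$ we obtain \eqref{eq:ap} for $s=d$. In particular $\sup_{t\leq T}\norm{z(t)}_d\leq C_1\norm\phi_d$. If $2C_1\delta_2\leq\delta_1$, the continuity of $t\mapsto\norm{z(t)}_d$ now removes the assumption made at the start.

For $d<s\leq d+2$ take $w_j=2^{jd}\min(2^j,2^N)^{s-d}$. Then $M_w<\infty$ by the case $s=d$. By \eqref{N1} and \eqref{eq:Imm},
\[
[\cR(z,z)]_w\leq C\norm z_{Y^d}M_w\leq C\delta_2M_w.
\]
For $\delta_2$ small, \eqref{eq:Mw} gives $M_w\leq C\norm\phi_s$. We let $N\to\infty$ again, and \eqref{eq:ap} is proved.

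{\bf Step 2.} We estimate differences. Let $z$ and $\tilde z$ be solutions on $[0,T]$ with coefficients $(\mu,\nu)$ and $(\tilde\mu,\tilde\nu)$, whose data satisfy $\norm\phi_d,\norm{\tilde\phi}_d\leq\delta_2$. Put $\sigma=|\mu-\tilde\mu|+|\nu-\tilde\nu|$. Terms with the factor $\sigma$ are omitted when $\sigma=0$.

Equip $W=z-\tilde z$ with the drift $z$. The family \eqref{eq:G} for $W$ is
\begin{align}\label{eq:GW}
G=-\cR(z,W)-\cR(W,\tilde z)-\mathcal T(W,\tilde z)+H,
\end{align}
where $H^\pm_{j\theta}=(a-\tilde a)\Delta\tilde z^\pm_{j\theta}+(b-\tilde b)\Delta\tilde z^\mp_{j\theta}$. By \eqref{eq:ap}, $[H]_s\leq C\sigma T\norm{\tilde\phi}_{s+2}$ for $s\in\{d-1,d\}$.

We claim first that
\begin{align}\label{eq:weak}
\norm W_{Y^{d-1}}\leq C\big(\norm{\phi-\tilde\phi}_{d-1}+\sigma T\norm{\tilde\phi}_{d+1}\big).
\end{align}
We may assume that the right side is finite. Then so is the left side, by Lemma \ref{lem:diss} and \eqref{N3}. For $w_j=2^{j(d-1)}$, the coefficient in \eqref{N1} is $2^{(d-1)(k+l)}2^{k\wedge l}$, and the factor $2^{k\wedge l}$ can be placed on either function. Thus \eqref{N1}, \eqref{eq:Imm} and \eqref{N2} yield
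\[
[G-H]_{d-1}\leq C\big(\norm z_{Y^d}+\norm{\tilde z}_{Y^d}\big)\norm W_{Y^{d-1}}\leq C\delta_2\norm W_{Y^{d-1}}.
\]
After decreasing $\delta_2$, Lemma \ref{lem:diss} gives \eqref{eq:weak}. The case $\sigma=0$, $\phi=\tilde\phi$ is the uniqueness assertion of the theorem.

Now assume that $\norm{\tilde\phi}_{d+2}<\infty$. By the Cauchy-Schwarz inequality,
\begin{align}\label{eq:interp}
\norm{\tilde\phi}_{d+1}^2\leq\delta_2\norm{\tilde\phi}_{d+2}.
\end{align}
We check that $\norm W_{Y^d}<\infty$. By bilinearity, $\cR(z,W)+\cR(W,\tilde z)=\cR(z,z)-\cR(\tilde z,\tilde z)$, which is finite in $[\cdot]_d$ by \eqref{N1} and Step 1. The remaining terms of \eqref{eq:GW} are finite in $[\cdot]_d$ by \eqref{N2} and \eqref{eq:ap}. So Lemma \ref{lem:diss} applies.

By \eqref{N1} and \eqref{eq:Imm}, $[\cR(z,W)]_d+[\cR(W,\tilde z)]_d\leq C\delta_2\norm W_{Y^d}$, and this can be absorbed if $\delta_2$ is small. Using \eqref{N2} and \eqref{eq:ap} for the transport part, we arrive at
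\begin{align}\label{eq:top}
\norm W_{Y^d}\leq C\norm{\phi-\tilde\phi}_d+C\sigma T\norm{\tilde\phi}_{d+2}+C\norm{\tilde\phi}_{d+1}\min\Big(\norm W_{Y^{d-1}},\int_0^T\norm W_d\,dt\Big).
\end{align}
The first entry of the minimum, with \eqref{eq:weak} and \eqref{eq:interp}, gives
\begin{align}\label{eq:D1}
\sup_{t\leq T}\norm{W(t)}_d\leq C\big(\norm{\phi-\tilde\phi}_d+\norm{\tilde\phi}_{d+1}\norm{\phi-\tilde\phi}_{d-1}+\sigma T\norm{\tilde\phi}_{d+2}\big).
\end{align}
Since \eqref{eq:top} holds on every interval $[0,t]\subset[0,T]$, the second entry and Gronwall's inequality give
\begin{align}\label{eq:D2}
\sup_{t\leq T}\norm{W(t)}_d\leq Ce^{CT\norm{\tilde\phi}_{d+1}}\norm{\phi-\tilde\phi}_d\qquad\text{if }\sigma=0.
\end{align}
This fixes $\delta_2\leq1$.

{\bf Step 3.} We construct the solution and prove \eqref{T1} and \eqref{eq:BS}.

Let first $\phi\in E\cap H^\infty$, with $\norm\phi_d\leq\delta_2$ and $\norm\phi_{d+1}<\infty$. The classical energy method (see \cite{ST,Sch,CKS}) gives a maximal solution $z\in C([0,T^*);H^\infty)$, and $\int_0^{T^*}\norm{\na z}_{L^\infty}dt=\infty$ if $T^*<\infty$. We show that $z\in C([0,T^*);E)$.

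Apply Lemma \ref{lem:diss}, with drift $0$, to solutions of the linear part of \eqref{eq:Z} whose spectrum lies in an annulus. Such data are dense in $E$, so the linear part generates a bounded, strongly continuous semigroup on $E$. The products $z^\pm\otimes z^\mp$ are continuous in time with values in $W^{d+2,1}$, and
\[
\norm{\dD_j\PP\dv(z^\pm\otimes z^\mp)}_{L^1}\leq C2^j\min(1,2^{-j(d+2)})\norm{z^\pm\otimes z^\mp}_{W^{d+2,1}}.
\]
Hence the nonlinear term is continuous with values in $E$, and so is $z$ by Duhamel's formula. Step 1 now gives $\norm{\na z(t)}_{L^\infty}\leq C\norm{z(t)}_{d+1}\leq C\norm\phi_{d+1}$. Therefore $T^*=\infty$.

Next choose $\delta\leq\delta_2$ so small that $\norm{\dot S_N\phi}_d\leq\delta_2/2$ for all $\phi\in\mathcal B_\delta$ and $N\in\Z$. Let $\phi\in\mathcal B_\delta$ and fix $N$. For $M>-N$, the data $(\dot S_N-\dot S_{-M})\phi$ are of the type just treated. They are bounded by $C2^N$ in $\norm\cdot_{d+1}$, and they converge to $\dot S_N\phi$ in $E$ as $M\to\infty$. By \eqref{eq:D2}, their solutions converge in $C([0,T];E)$ for every $T$. The limit is a global solution $z^{(N)}$ with data $\dot S_N\phi$.

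For $N'>N$, the spectrum of $(\dot S_{N'}-\dot S_N)\phi$ lies in $\{|\xi|\geq\frac342^N\}$. Consequently
\begin{align}\label{eq:bal}
\norm{\dot S_N\phi}_{d+1}\norm{(\dot S_{N'}-\dot S_N)\phi}_{d-1}\leq C2^N\cdot2^{-N}\norm{(\dot S_{N'}-\dot S_N)\phi}_d,
\end{align}
and \eqref{eq:D1} with $\sigma=0$ gives
\[
\sup_{t\geq0}\norm{z^{(N')}(t)-z^{(N)}(t)}_d\leq C\norm{(\dot S_{N'}-\dot S_N)\phi}_d.
\]
So $z^{(N)}$ converges in $E$, uniformly for $t\geq0$, to a global solution with data $\phi$. Letting $N'\to\infty$ we obtain \eqref{eq:BS}. The bound \eqref{T1} follows from \eqref{eq:ap}, and part 1) is proved.

{\bf Step 4.} We prove the uniform continuous dependence. Let $\phi,\psi\in\mathcal B_\delta$. We apply \eqref{eq:BS} to both of them, and \eqref{eq:D2} to $\dot S_N\phi$ and $\dot S_N\psi$:
\begin{align*}
\norm{\Phi^{\mu,\nu}(\phi)-\Phi^{\mu,\nu}(\psi)}_{L^\infty_T\dot B^d_{1,1}}\leq{}&C\norm{\phi-\dot S_N\phi}_d+C\norm{\psi-\dot S_N\psi}_d\\
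&+Ce^{C2^NT}\norm{\dot S_N(\phi-\psi)}_d.
\end{align*}
Since $\norm{\psi-\dot S_N\psi}_d\leq\norm{\phi-\dot S_N\phi}_d+C\norm{\phi-\psi}_d$, this is \eqref{T2}.

{\bf Step 5.} It remains to prove the ideal limit. We apply \eqref{eq:BS} with the coefficients $(\mu,\nu)$ and $(0,0)$. The two solutions with data $\dot S_N\phi$ are compared by \eqref{eq:D1}, with $\sigma\leq2\e$. This gives
\begin{align*}
\norm{\Phi^{\mu,\nu}(\phi)-\Phi^{0,0}(\phi)}_{L^\infty_T\dot B^d_{1,1}}&\leq C\norm{\phi-\dot S_N\phi}_d+C\e T\norm{\dot S_N\phi}_{d+2}\\
&\leq C\sum_{j\geq N-1}2^{jd}\norm{\phi_j}_{L^1}+C\sum_{j\leq N}\e T4^j\,2^{jd}\norm{\phi_j}_{L^1}.
\end{align*}
For $\e>0$, the choice of $N\in\Z$ with $1\leq\e T4^N<4$ yields \eqref{T3}. Its right side tends to zero with $\e T$ by dominated convergence. Theorem \ref{th1} is proved. \qed

\section{Proof of Theorem \ref{th2}}

We use a weak vortex tube along the magnetic field. It is so long that the two waves have no time to separate, and yet it is small in $X$ because $p>1$.

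{\bf Step 1.} We choose a flow that is independent of $x_1$. Let $(\varrho,\alpha)$ be polar coordinates for $x'\in\R^2$, so that $x'^\perp\cdot\na_{x'}=\p_\alpha$. Take $\omega,\vartheta\in C_c^\infty((0,\infty))$ with $\vartheta\not\equiv0$ and $\omega'\neq0$ on $\operatorname{supp}\vartheta$. Set
\[
\beta(t,x')=\vartheta(\varrho)\sin\big(\alpha-t\omega(\varrho)\big),\qquad U(t,x')=\big(\p_\alpha\beta,\ \omega(\varrho)x'^\perp\big).
\]
Then $U$ solves the three-dimensional Euler equations with pressure $\Pi=-\int_\varrho^\infty s\,\omega(s)^2ds$. Both $U$ and $\Pi$ are supported in a fixed disc in $x'$.

The first component $U_1(t)$ has constant nonzero norm in $L^p(\R^2)$. It tends weakly to zero as $t\to\infty$, by the Riemann-Lebesgue lemma. So it is not precompact in $L^p(\R^2)$, and hence it is unbounded in $\dot B^{3/p}_{p,\infty}(\R^2)$. On functions of $x'$ alone, $\dD_j$ acts as the two-dimensional Littlewood-Paley operator. Given $A>0$, we can therefore fix $\tau>0$ and $j\in\Z$ with
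\begin{align}\label{eq:A}
2^{3j/p}\norm{\dD_jU(\tau)}_{L^p(\R^2)}>A.
\end{align}

{\bf Step 2.} We localize in $x_1$. Let $c_0\in C_c^\infty(\R;[0,1])$ be equal to $1$ on $[-1,1]$. For $L\geq1$ put $c=c_0(x_1/L)$ and
\[
U^L(t,x)=c\,U(ct,x')-\big(0,\ \p_1[c\,\beta(ct,x')]\,x'^\perp\big).
\]
This field is divergence free, equals $U$ for $|x_1|\leq L$, and is supported in a set of measure $O(L)$. For constant $c$, the field $cU(ct,x')$ solves the Euler equations with pressure $c^2\Pi$. Each derivative in $x_1$ produces a factor $L^{-1}$. Hence, for $0\leq t\leq\tau$,
\[
\norm{\p_tU^L+\PP(U^L\cdot\na U^L)}_{L^2}+\norm{\p_1U^L}_{L^2}\leq C_\tau L^{-1/2},\qquad\norm{U^L}_{W^{1,\infty}}\leq C_\tau.
\]

Fix $\gamma\in(1/p,1)$, and set $\lambda=L^{-\gamma}$ and $\phi^\pm=\lambda U^L(0)$. Then
\begin{align}\label{eq:small}
\norm\phi_X\leq C\norm\phi_{W^{3,p}}\leq C_2\lambda L^{1/p},
\end{align}
where $C_2$ is independent of $A$ and $L$. The right side tends to zero as $L\to\infty$. If the solution $z$ with these data blows up for arbitrarily large $L$, there is nothing more to prove. We thus assume that it is global for all large $L$.

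On $[0,\tau/\lambda]$, the pair $\tilde z^\pm(t)=\lambda U^L(\lambda t)$ solves the ideal system \eqref{eq:Z} up to an error of size $C_\tau\lambda L^{-1/2}$ in $L^2$. Also $\norm{\na\tilde z}_{L^\infty}\leq C_\tau\lambda$. The energy estimate for the difference gives
\[
\frac d{dt}\norm{z-\tilde z}_{L^2}\leq C_\tau\lambda\norm{z-\tilde z}_{L^2}+C_\tau\lambda L^{-1/2},
\]
and therefore
\begin{align}\label{eq:err}
\norm{z^+(\tau/\lambda)-\lambda U^L(\tau)}_{L^2}\leq C_\tau L^{-1/2}.
\end{align}

{\bf Step 3.} We bound $\norm{z(\tau/\lambda)}_X$ from below. Let $\mathcal Mf(x')=L^{-1}\int_{-L/2}^{L/2}f\,dx_1$, so that
\[
\norm{\mathcal Mf}_{L^q(\R^2)}\leq L^{-1/q}\norm f_{L^q(\R^3)},\qquad1\leq q<\infty.
\]
By \eqref{eq:err},
\[
\norm{\mathcal M\dD_j\big(\lambda^{-1}z^+(\tau/\lambda)-U^L(\tau)\big)}_{L^2(\R^2)}\leq C_\tau(\lambda L)^{-1}\to0\qquad\text{as }L\to\infty.
\]
Moreover $\mathcal M\dD_jU^L(\tau)\to\dD_jU(\tau)$ uniformly, because $U^L(\tau)-U(\tau)$ is bounded and vanishes for $|x_1|\leq L$. Fatou's lemma and \eqref{eq:A} now give
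\[
\liminf_{L\to\infty}\frac{\norm{z(\tau/\lambda)}_X}{\lambda L^{1/p}}\geq\liminf_{L\to\infty}2^{3j/p}\lambda^{-1}\norm{\mathcal M\dD_jz^+(\tau/\lambda)}_{L^p(\R^2)}>A.
\]
In view of \eqref{eq:small}, it suffices to take $A=C_2K$ and then $L$ large. \qed

\end{document}
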